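\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{float}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\newcommand{\N}{{\mathbb N}}

\begin{document}

\title[Almost primes and Behrend's problem]{Almost primes and the exact solution of Behrend's extremal problem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A set of positive integers is primitive if none of its members divides another. The problem of maximizing $\sum 1/n$ over primitive subsets of $[1,x]$ goes back to Behrend in 1935, and Erd\H os, S\'ark\"ozy, and Szemer\'edi found the leading asymptotic of the maximum in 1967. We solve the problem exactly. For every $x$ there is a unique extremal set, which we describe explicitly by means of one recursively defined sequence $1,5,1081,\ldots$. We deduce that the integers with $k$ prime factors, for the best choice of $k$, miss the maximum by an amount of exact order $\log x/(\log\log x)^{3/2}$.
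\end{abstract}

\maketitle

\section{Introduction}

A set of positive integers is {\it primitive} if none of its members divides another. The basic examples are the sets $\N_k=\{n:\Omega(n)=k\}$ of $k$-almost primes, where $\Omega$ counts prime factors with multiplicity. We allow $\N_0=\{1\}$. Two theorems from 1935 limit the size of a primitive set $A$. Erd\H os \cite{Erd} showed that $f(A)=\sum_{n\in A}1/(n\log n)$ is uniformly bounded for $A\ne\{1\}$, and Behrend \cite{Beh} showed that
\begin{align*}
M(x):=\max_{\substack{A\subset[1,x]\\ A\text{ primitive}}}\ \sum_{n\in A}\frac1n \ \ll \ \frac{\log x}{\sqrt{\log\log x}}.
\end{align*}
Each theorem poses an extremal problem, and in each the natural candidates for the extremal sets are the almost primes.

For the sum $f$ the situation is now well understood. Banks and Martin \cite{BM} conjectured that $f(\N_k)$ decreases with $k$. When the prime factors are drawn from a sufficiently thin set, they proved that the $k$-almost primes are optimal among primitive sets of integers with at least $k$ prime factors. Lichtman \cite{L20} disproved their conjecture and showed that $f(\N_k)\to1$; see \cite{GLW} and \cite{Pad} for refinements. He later proved that the primes maximize $f$ \cite{L23}. Recently Alexeev et al.\ \cite{Alex} used Markov chains to prove that $f(A)\le 1+O(1/\log x)$ for primitive $A\subset[x,\infty)$, and to establish the Banks--Martin conjecture for odd integers.

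Less has been known about Behrend's problem. Pillai \cite{Pil} showed that Behrend's bound has the correct order. After work of Erd\H os \cite{Erd48} and Anderson \cite{And}, it was proved by Erd\H os, S\'ark\"ozy, and Szemer\'edi \cite{ESS} that
\begin{align}\label{eq:ESS}
M(x) \ \sim \ \frac{\log x}{\sqrt{2\pi\log\log x}},
\end{align}
the lower bound coming from $\N_k$ with $k=\lfloor\log\log x\rfloor$. There are extensions to other ranges and weights \cite{AKS}, \cite{Kuch}, and the method of \cite{Alex} recovers the order of $M(x)$, though not the constant. As far as we know, \eqref{eq:ESS} has remained the most precise result on $M(x)$, and the extremal sets have not been identified. We determine them for every $x$.

\section{Statement of results}

Define integers $x_0,x_1,\ldots$ as follows. Put $x_0=1$. Given $x_0,\ldots,x_{k-1}$, let
\begin{align*}
G_k(x)=\big\{n\in\N_k \ : \ d\,x_{k-\Omega(d)}\le x\ \text{ for all } d\mid n \text{ with } d>1\big\},
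\end{align*}
and let $x_k$ be the first point at which the odd members of this set outweigh the even ones,
\begin{align}\label{eq:rec}
x_k=\min\Big\{x \ : \sum_{n\in G_k(x)}\frac{(-1)^{n+1}}{n}>0\Big\}.
\end{align}
We shall see that the minimum exists, that $x_1=5$ and $x_2=1081$, and that $\log x_k\asymp e^k$. Now set
\begin{align*}
D_x=\big\{n \ : \ d\,x_{\Omega(n/d)}\le x\ \text{ for all } d\mid n\big\},\qquad A_x=\{n\in D_x \ : \ 2n\notin D_x\}.
\end{align*}

\begin{theorem}\label{thm:main}
For every $x\ge1$, the set $A_x$ is the unique primitive subset of $[1,x]$ with the largest reciprocal sum, and
\begin{align*}
M(x)=\sum_{n\in D_x}\frac{(-1)^{n+1}}{n}.
\end{align*}
Moreover, if $\kappa(t)=\max\{k:x_k\le t\}$, then
\begin{align}\label{eq:kappa}
A_x=\Big\{n\le x \ : \ \Omega(n)=\min_{d\mid n}\big(\Omega(d)+\kappa(x/d)\big)\Big\}.
\end{align}
\end{theorem}

For instance, the primes up to $x$ are extremal precisely when $5\le x<1081$. For $1081\le x<x_3$, the extremal set consists of the primes in $(x/5,x]$ together with the products $pq\le x$ of two primes $p,q\le x/5$. In general, \eqref{eq:kappa} asks $n$ to have $\kappa(x)=\log\log x+O(1)$ prime factors, unless a few of its prime factors are so large that a smaller number is required.

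Let $W_k(x)$ be the sum of $1/n$ over $n\in\N_k\cap[1,x]$. Theorem \ref{thm:main} lets us measure how far the almost primes are from being extremal, and sharpens \eqref{eq:ESS}.

\begin{theorem}\label{thm:asym}
For large $x$ we have
\begin{align*}
M(x)-\max_k W_k(x) \ \asymp \ \frac{\log x}{(\log\log x)^{3/2}},
\end{align*}
and
\begin{align*}
M(x)=\frac{\log x}{\sqrt{2\pi\log\log x}}\bigg(1+O\Big(\frac1{\log\log x}\Big)\bigg).
\end{align*}
\end{theorem}

We also solve the problem of Banks and Martin for Behrend's weight. Here $\N_k(\mathcal Q)$ denotes the members of $\N_k$ with all prime factors in $\mathcal Q$.

\begin{theorem}\label{thm:BM}
Let $k\ge1$. Among primitive sets $A\subset[1,x]$ with $\Omega(n)\ge k$ for all $n\in A$, the largest reciprocal sum is
\begin{align*}
W_k(x)+\sum_{\substack{n\in D_x\\ \Omega(n)>k}}\frac{(-1)^{n+1}}{n}.
\end{align*}
It is attained by $\N_k\cap[1,x]$ if and only if $x<x_{k+1}$. In that range, every such $A$ composed of primes from a set $\mathcal Q$, which may contain $2$, satisfies $f(A)\le f(\N_k(\mathcal Q)\cap[1,x])$.
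\end{theorem}

The proof compares a set of $k$-almost primes with its shadow in $\N_{k-1}$. Such comparisons go back to Sperner \cite{Sp}; for antichains in downsets of the Boolean lattice see Duffus, Howard, and Leader \cite{DHL}. As in \cite{BM}, we rely on complete multiplicativity of the weight and on log-concavity. The main new point is that an optimal set at level $k$ is forced to contain dilates of optimal sets from all lower levels. Together with one inequality on the growth of $x_k$, this determines the set completely.

We give the combinatorial argument in Section \ref{sec:shadow}, the growth inequality in Section \ref{sec:growth}, and the proof of Theorem \ref{thm:asym} in Section \ref{sec:large}. The letters $p,q$ denote primes, and an integer is $y$-smooth if it has no prime factor above $y$.

\section{The shadow method}\label{sec:shadow}

For a finite set $E$ of positive integers, write
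\begin{align*}
w(E)=\sum_{n\in E}\frac1n,\qquad \partial E=\{n/p:n\in E,\ p\mid n\},\qquad E/d=\{m:dm\in E\}.
\end{align*}
The {\it excess} of a finite set $E\subset\N_k$ is $\Delta(E)=w(E)-w(\partial E)$. In particular $\Delta(\emptyset)=0$ and $\Delta(\{1\})=1$.

Let $A$ be a finite primitive set, and let $E_k$ be the set of $k$-almost primes that divide a member of $A$. Then $\partial E_{k+1}\subset E_k$, and by primitivity $A\cap\N_k=E_k\setminus\partial E_{k+1}$. Hence
\begin{align}\label{eq:tel}
w(A)=\sum_{k\ge0}\Delta(E_k).
\end{align}
We shall maximize the terms of this sum separately, and find that the maximizers fit together.

Call $E$ {\it $(k,x)$-optimal} if it has the largest excess among the subsets of $\N_k\cap[1,x]$. Call $E$ {\it solid} if $\Delta(T)\le\Delta(E)$ for every proper subset $T$ of $E$, and {\it strictly solid} if all these inequalities are strict. An optimal set is solid. An optimal set that is minimal under inclusion is strictly solid. A nonempty strictly solid set has positive excess.

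\begin{lemma}\label{lma:divide}
Suppose $d$ divides a member of $E\subset\N_k$. If $E$ is solid, or strictly solid, then so is $E/d$.
\end{lemma}
\begin{proof}
Let $S=E/d$, let $T$ be a proper subset of $S$, and put $E'=E\setminus d(S\setminus T)$. If $m\in\partial S\setminus\partial T$, then $dm\in\partial E$. Also $dm\notin\partial E'$, since $dmp\in E'$ would give $mp\in T$. Thus $\partial E\setminus\partial E'$ contains $d(\partial S\setminus\partial T)$, and so
\begin{align*}
\Delta(E)-\Delta(E') \ \le \ \frac{\Delta(S)-\Delta(T)}{d}.
\end{align*}
Both assertions follow.
\end{proof}

\begin{lemma}\label{lma:adjoin}
Let $E$ be $(k,x)$-optimal, and let $S\subset\N_{k-\Omega(d)}$ be solid. Suppose that $dS\subset[1,x]$, and that $(d/p)S\subset\partial E$ for every $p\mid d$. Then $E\cup dS$ is $(k,x)$-optimal. If $S$ is strictly solid, then $dS\subset E$.
\end{lemma}
\begin{proof}
Let $T=S\cap(E/d)$. A member of $\partial(dS)$ lies in $d\,\partial S$ or in one of the sets $(d/p)S$. Since $d\,\partial T\subset\partial E$, every member of $\partial(E\cup dS)\setminus\partial E$ therefore lies in $d(\partial S\setminus\partial T)$. By optimality of $E$,
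\begin{align*}
0 \ \ge \ \Delta(E\cup dS)-\Delta(E) \ \ge \ \frac{\Delta(S)-\Delta(T)}{d} \ \ge \ 0.
\end{align*}
So equality holds throughout. If $S$ is strictly solid, this forces $T=S$.
\end{proof}

From now on we define
\begin{align*}
x_k&=\min\{x:\ \Delta(E)>0\text{ for some }E\subset\N_k\cap[1,x]\} && (k\ge0),\\
y_k&=\min\{y:\ \Delta(E)>0\text{ for some set $E\subset\N_k$ of $y$-smooth numbers}\} && (k\ge1),
\end{align*}
and we form $G_k(x)$, $D_x$, $A_x$, and $\kappa$ with these $x_k$. We check in Section \ref{sec:growth} that $x_k$ and $y_k$ are finite, and in the proof of Theorem \ref{thm:main} that the $x_k$ obey \eqref{eq:rec}.

For each $k$, fix a $(k,x_k)$-optimal set $R_k$ that is minimal under inclusion. It is nonempty and strictly solid, and $R_0=\{1\}$. If $k\ge1$, some prime $q\ge y_k$ divides a member of $R_k$, and $R_k/q$ has positive excess by Lemma \ref{lma:divide}. Hence
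\begin{align}\label{eq:lowergrowth}
x_k \ \ge \ y_k\,x_{k-1} \ \ge \ 2x_{k-1}.
\end{align}
We need a companion upper bound, whose proof is deferred to Section \ref{sec:growth}.

\begin{proposition}\label{prop:growth}
For all $k\ge1$ we have $x_k\le y_{k+1}\,x_{k-1}$.
\end{proposition}

The next lemma rules out ties.

\begin{lemma}\label{lma:ties}
If $\N_k\cap[1,x]$ has a nonempty solid subset, then $x\ge x_k$.
\end{lemma}
\begin{proof}
This is clear for $k=0$. Suppose $k\ge1$ and $x<x_k$. Then the optimal excess is $0$, so the given solid set is optimal. Enlarge it to an optimal set $E$ that is maximal under inclusion, and let $2^i$ be the highest power of $2$ dividing a member of $E$.

If $i<k$, choose $p$ so that $2^ip$ divides a member of $E$, and put $S=E/(2^ip)$. Then $S$ is nonempty and solid, $2^{i+1}S\subset[1,x]$, and $2^iS\subset\partial E$. Lemma \ref{lma:adjoin} and maximality give $2^{i+1}S\subset E$, contrary to the choice of $i$.

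Thus $2^k\in E$. Now $\Delta(E)$ is a signed sum of unit fractions in which exactly one denominator is divisible by $2^k$. So $\Delta(E)\neq0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:level}
For all $k\ge0$ and $x\ge1$, the only $(k,x)$-optimal set is $D_x\cap\N_k$.
\end{proposition}
\begin{proof}
Let $E$ be optimal. If $n\in E$ and $d\mid n$, then $E/d$ is a nonempty solid subset of $\N_{\Omega(n/d)}\cap[1,x/d]$. Lemma \ref{lma:ties} gives $x/d\ge x_{\Omega(n/d)}$, so
\begin{align}\label{eq:upper}
E\subset D_x\cap\N_k.
\end{align}
For the reverse inclusion we may assume $k\ge1$. We may also assume $x\ge x_k$, as otherwise the right side of \eqref{eq:upper} is empty. Finally, we may assume that $E$ is a minimal optimal set. Then $E$ is nonempty and strictly solid.

We use the following claim twice. {\it Let $S_k=E$, and for $0\le j<k$ let $S_j\subset\partial S_{j+1}$ be strictly solid. If $\Omega(n)\le k$ and $dS_{k-\Omega(d)}\subset[1,x]$ for all $d\mid n$, then $nS_{k-\Omega(n)}\subset E$.}

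To prove the claim, we show that $dS_{k-\Omega(d)}\subset E$ for $d\mid n$ by induction on $\Omega(d)$. The case $d=1$ is trivial. Let $d>1$ and $j=k-\Omega(d)$. For each $p\mid d$ we know that $(d/p)S_{j+1}\subset E$, and hence $(d/p)S_j\subset\partial E$. Lemma \ref{lma:adjoin} now gives $dS_j\subset E$.

For the first application, define $S_{j-1}=S_j/q_j$ for $j=k,\ldots,1$, where $q_j$ is the largest prime dividing a member of $S_j$. By Lemma \ref{lma:divide} these sets are nonempty and strictly solid, so $q_j\ge y_j$. Let $n\in R_{k-1}$, and let $d\mid n$ with $\Omega(d)=i$. Applying \eqref{eq:upper} to $R_{k-1}$, and then Proposition \ref{prop:growth}, we find
\begin{align*}
d \ \le \ \frac{x_{k-1}}{x_{k-1-i}} \ \le \ y_ky_{k-1}\cdots y_{k-i+1} \ \le \ q_kq_{k-1}\cdots q_{k-i+1}.
\end{align*}
Since $q_k\cdots q_{k-i+1}S_{k-i}\subset E$, it follows that $dS_{k-i}\subset[1,x]$. The claim gives $nS_1\subset E$, and so $n\in\partial E$. We have shown that $R_{k-1}\subset\partial E$. This holds for all $k\ge1$ and $x\ge x_k$, so in particular $R_{j-1}\subset\partial R_j$ for every $j\ge1$.

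We may therefore apply the claim again, now with $S_j=R_j$ for $j<k$. As $R_j\subset[1,x_j]$, every $n\in D_x\cap\N_k$ satisfies its hypothesis. Hence $nR_0\subset E$, that is, $n\in E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:tel} and Proposition \ref{prop:level}, every primitive $A\subset[1,x]$ satisfies
\begin{align*}
w(A) \ \le \ \sum_{k\ge0}\Delta(D_x\cap\N_k),
\end{align*}
with equality if and only if $D_x$ is the set of divisors of members of $A$. Since $x_k$ increases, $D_x$ is closed under taking divisors, and clearly $D_x\subset[1,x]$. So equality holds for exactly one primitive set, the set of members of $D_x$ that are maximal under divisibility.

For any $n$ and $p$, each divisor of $2n$ is at most as large as some divisor of $pn$ with the same number of prime factors. Hence
\begin{align}\label{eq:shift}
pn\in D_x\ \Longrightarrow\ 2n\in D_x,\qquad\qquad pn\in G_k(x)\ \Longrightarrow\ 2n\in G_k(x).
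\end{align}
Thus the set of maximal members of $D_x$ is $A_x$, and
\begin{align*}
M(x)=\sum_{n\in D_x}\frac1n-\sum_{2n\in D_x}\frac1n=\sum_{n\in D_x}\frac{(-1)^{n+1}}n.
\end{align*}

An integer $n\le x$ lies in $D_x$ if and only if $\Omega(n/d)\le\kappa(x/d)$ for all $d\mid n$. By \eqref{eq:lowergrowth}, we have $2n\in D_x$ if and only if $d\,x_{\Omega(n/d)+1}\le x$ for all $d\mid n$, that is, if and only if all those inequalities are strict. This proves \eqref{eq:kappa}.

It remains to verify \eqref{eq:rec}. By \eqref{eq:shift} we have $\partial G_k(x)=\{n:2n\in G_k(x)\}$, so the sum in \eqref{eq:rec} equals $\Delta(G_k(x))$. This is at most $0$ for $x<x_k$, because $G_k(x)\subset[1,x]$. For $x\ge x_k$ we have $G_k(x)=D_x\cap\N_k$, which is optimal and so has positive excess.
\end{proof}

From $-\frac12+\frac13<0<-\frac12+\frac13+\frac15$ we get $x_1=5$, and likewise $y_1=5$. We shall see that $y_2>67$, so $x_2>25$ by \eqref{eq:lowergrowth}. For $x\ge25$,
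\begin{align*}
\Delta(G_2(x))=\frac1{30}\sum_{p\le x/5}\frac1p \ - \ \frac13 \ + \sum_{\substack{7\le p\le q\\ pq\le x}}\frac1{pq}.
\end{align*}
This is nondecreasing in $x$. It is about $-0.0002$ at $x=1080$ and about $0.0007$ at $x=1081$, so $x_2=1081$.

\begin{proof}[Proof of Theorem \ref{thm:BM}]
As in \eqref{eq:tel}, we have
\begin{align}\label{eq:telk}
w(A)=w(E_k)+\sum_{j>k}\Delta(E_j) \ \le \ W_k(x)+\sum_{j>k}\Delta(D_x\cap\N_j).
\end{align}
Equality holds when $A$ consists of the members of $A_x$ with more than $k$ prime factors, together with the members of $\N_k\cap[1,x]$ that divide none of them. By \eqref{eq:shift}, the last sum in \eqref{eq:telk} is the alternating sum in the theorem. Its terms are nonnegative, and they all vanish if and only if $x<x_{k+1}$.

Now let $x<x_{k+1}$, and let $A$ be composed of primes in $\mathcal Q$. For $t\le x$, the identity in \eqref{eq:telk} applied to $A\cap[1,t]$ gives $w(A\cap[1,t])\le w(\N_k(\mathcal Q)\cap[1,t])$. The bound for $f(A)$ follows by partial summation.
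\end{proof}

\section{Growth of the thresholds}\label{sec:growth}

We now prove Proposition \ref{prop:growth}, using only \eqref{eq:lowergrowth} from the previous section. Write
\begin{align*}
P_y(i)=\sum_{p\le y}\frac1{p^i},\qquad \lambda(y)=P_y(1),\qquad \tau(y)=\sum_{i\ge2}P_y(i)=\sum_{p\le y}\frac1{p(p-1)},\qquad H_n=\sum_{i\le n}\frac1i.
\end{align*}
Let $B=0.261497\cdots$ be Mertens' constant and $\gamma$ Euler's constant. Rosser and Schoenfeld \cite[Theorem 5]{RS} proved
\begin{align}\label{eq:RS}
-\frac1{2\log^2y} \ < \ \lambda(y)-\log\log y-B \ < \ \frac1{2\log^2y},
\end{align}
the left inequality for $y>1$ and the right for $y\ge286$. We also use the numerical values
\begin{align}\label{eq:const}
\lambda(100)=1.8028\cdots,\qquad 0.77<\tau(100)<\tau(\infty)<0.7732,\qquad \sum_p\frac1{(p-1)^2}<1.376.
\end{align}
Recall that a product of power series with nonnegative log-concave coefficients, and no internal zeros, again has these properties. Coefficients with negative index are taken to be $0$.

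\subsection{A criterion for $y_k$}
Let $h_j=h_j(y)$ be the reciprocal sum of the $y$-smooth members of $\N_j$. Then $\sum_jh_jz^j=\prod_{p\le y}(1-z/p)^{-1}$, so $(h_j)$ is log-concave. Logarithmic differentiation gives a finite form of the recurrence in \cite[Proposition 3.1]{L20},
\begin{align}\label{eq:hrec}
jh_j=\sum_{i\ge1}P_y(i)\,h_{j-i}.
\end{align}
A weighted ranked poset has the normalized matching property if each subset of a level takes up no larger a proportion of that level, by weight, than its shadow does of the level below. By the product theorem of Harper \cite{Har} and Hsieh--Kleitman \cite{HK}, a finite product of such posets has this property too, provided each factor has log-concave level weights. Apply this to the chains $\{1,p,\ldots,p^k\}$ for $p\le y$, with weights $1/n$. For every set $E\subset\N_k$ of $y$-smooth numbers we obtain $w(E)/h_k\le w(\partial E)/h_{k-1}$, with equality for the whole level. Therefore
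\begin{align}\label{eq:ycrit}
y\ge y_k\quad\Longleftrightarrow\quad h_k(y)>h_{k-1}(y).
\end{align}
By \eqref{eq:hrec} this holds once $\lambda(y)>k$. So $y_k$ is finite, and so is $x_k\le y_k^k$.

\subsection{A criterion for $x_k$}
To bound $x_k$ more sharply we use the familiar analogy between large prime factors and the cycles of a permutation. Given $r$ and $N$, define $c_j$ by
\begin{align*}
C(z)=\sum_{j\ge0}c_jz^j=\prod_{p\le r}\Big(1-\frac zp\Big)^{-1}\prod_{l=1}^N\Big(1+\frac zl\Big).
\end{align*}
Put $u_r=\exp(\gamma-B+\lambda(r))$, so that $3.15<u_3<3.16$ and $8.31<u_{100}<8.33$.

\begin{lemma}\label{lma:model}
Let $r\in\{3,100\}$ and $k,N\ge1$. If $c_k>c_{k-1}$, then $\log x_k\le u_r(N+0.6k)$.
\end{lemma}
\begin{proof}
Write $u=u_r$. For $i\ge1$ we have $H_i<\log(i+\frac12)+\gamma+1/(24i^2)$ by \cite{DeT}. Since $u>3.15$, we also have
\begin{align*}
\log\frac{i+0.6}{i+0.5} \ \ge \ \frac{0.1}{i+0.6} \ \ge \ \frac1{24i^2}+\frac1{2u^2(i+0.6)^2}.
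\end{align*}
(After multiplying by $i+0.6$, it suffices to check the second inequality at $i=1$.) Hence \eqref{eq:RS} gives
\begin{align}\label{eq:mass}
\lambda\big(e^{u(i+0.6)}\big)-\lambda(r) \ \ge \ H_i.
\end{align}
For $p>r$, let $\theta(i,p)$ be the length of the intersection of the intervals
\begin{align*}
(H_{i-1},H_i]\qquad\text{and}\qquad\big(\lambda(p-1)-\lambda(r),\ \lambda(p)-\lambda(r)\big].
\end{align*}
Then $\sum_p\theta(i,p)=1/i$ and $\sum_i\theta(i,p)=1/p$. By \eqref{eq:mass}, $\theta(i,p)>0$ implies $\log p\le u(i+0.6)$.

Write $n=sq_1\cdots q_j$, where $s$ is $r$-smooth and each $q_l>r$, and let $v_p(n)$ be the exponent of $p$ in $n$. Define
\begin{align*}
g(n)=\prod_{p>r}\frac1{v_p(n)!}\ \sum_{i_1+\cdots+i_j\le N}\ \prod_{l=1}^jq_l\,\theta(i_l,q_l),
\end{align*}
where the $i_l$ are positive integers and $g(n)=1$ if $j=0$. This function has three properties.

First, $g(np)\le g(n)$ for every $p$. This is trivial for $p\le r$, and for $p>r$ it follows from $\sum_ip\,\theta(i,p)=1$. Second, $g(n)>0$ implies $\log n\le u(N+0.6\,\Omega(n))$, since $\log r<0.6u$. Third, $\sum_{n\in\N_j}g(n)/n=c_j$ for every $j$. Indeed, the sum of $g(n)z^{\Omega(n)}/n$ over integers with no prime factor up to $r$ is
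\begin{align*}
\sum_{j\ge0}\frac{z^j}{j!}\sum_{i_1+\cdots+i_j\le N}\frac1{i_1\cdots i_j} \ = \ [T^N]\,(1-T)^{-1-z} \ = \ \prod_{l=1}^N\Big(1+\frac zl\Big),
\end{align*}
and the sum over $s$ supplies the other factor of $C(z)$.

For $t\ge0$ let $E(t)=\{n\in\N_k:g(n)>t\}$. By the first property, $g>t$ on $\partial E(t)$. So by the third,
\begin{align*}
\int_0^\infty\Delta(E(t))\,dt \ \ge \ c_k-c_{k-1} \ > \ 0.
\end{align*}
Thus some $E(t)$ has positive excess, and the second property completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:growth} for $k\le9$}
As observed in \cite{BM}, $h_2>h_1$ is equivalent to $(\lambda(y)-1)^2>1-P_y(2)$. This fails at $y=67$ and holds at $y=97$. Hence $y_2>67>x_1$, which is the case $k=1$, and also $x_2\le97^2<e^{10}$.

Put $b_1=1.6$ and $b_2=4.2$, and take $b_3,\ldots,b_{10}$ from Figure \ref{fig:small}. The third column of the figure gives an upper bound for $h_k/h_{k-1}$ at $y=e^{b_k}$. It is obtained from \eqref{eq:hrec}, using \eqref{eq:RS} for $\lambda(y)$, and $0<P_\infty(i)-P_y(i)<1/y$ for $i\ge2$.\footnote{To six places, $P_\infty(2),\ldots,P_\infty(10)$ are $0.452247$, $0.174763$, $0.076993$, $0.035755$, $0.017070$, $0.008284$, $0.004061$, $0.002004$, $0.000994$.} The fifth column gives a lower bound for $c_k/c_{k-1}$, with $r=3$ and the listed $N$. It is obtained from the recurrence
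\begin{align*}
jc_j=\sum_{i=1}^j\Big(2^{-i}+3^{-i}-(-1)^i\sum_{l\le N}l^{-i}\Big)c_{j-i}.
\end{align*}
Each entry requires at most ten steps of the relevant recurrence.

\begin{figure}[H]
\caption{Data for small $k$. Columns 3 and 6 are upper bounds, and column 5 is a lower bound.}\label{fig:small}
\begin{center}
\begin{tabular}{c|rc|rc|rr}
$k$ & $b_k$ & $h_k/h_{k-1}$ & $N$ & $c_k/c_{k-1}$ & $3.16(N+0.6k)$ & $b_{k+1}+\sum_{j<k}b_j$\\
\hline
3 & 10 & 0.984 & 8 & 1.021 & 31.0 & 31.8\\
4 & 26 & 0.992 & 24 & 1.023 & 83.5 & 83.8\\
5 & 68 & 0.995 & 66 & 1.018 & 218.1 & 221.8\\
6 & 180 & 0.997 & 180 & 1.016 & 580.2 & 584.8\\
7 & 475 & 0.997 & 480 & 1.013 & 1530.1 & 1549.8\\
8 & 1260 & 0.997 & 1290 & 1.011 & 4091.6 & 4114.8\\
9 & 3350 & 0.997 & 3450 & 1.009 & 10919.1 & 11024.8\\
10 & 9000 & 0.998 & & & &
\end{tabular}
\end{center}
\end{figure}

By \eqref{eq:ycrit} we have $\log y_j>b_j$ for $1\le j\le10$. In particular $y_3>e^{10}>x_2$, which settles $k=2$. For $3\le k\le9$, Lemma \ref{lma:model} and \eqref{eq:lowergrowth} give
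\begin{align*}
\log x_k \ \le \ 3.16(N+0.6k) \ < \ b_{k+1}+\sum_{j<k}b_j \ < \ \log y_{k+1}+\log x_{k-1}.
\end{align*}

\subsection{Proof of Proposition \ref{prop:growth} for $k\ge10$}
Fix $k\ge10$ and $r=100$, and write $Q_i=P_{100}(i)$. For $l\ge1$ put
\begin{align*}
\alpha_l=\frac{\max(k+1-l,0)}{k+0.2},\qquad \beta_l=\frac{\max(k-l,0)}{k+0.6},\qquad\text{and let}\quad \delta=\sum_{i\ge2}Q_i\,(1-\alpha_1\cdots\alpha_{i-1}).
\end{align*}
Since $1-\alpha_l\le(l-0.8)/10.2$, we see from \eqref{eq:const} that
\begin{align*}
0 \ \le \ \delta \ \le \ \frac1{10.2}\sum_p\Big(\frac1{(p-1)^3}+\frac{0.2}{(p-1)^2}\Big) \ < \ 0.17.
\end{align*}
Also $0\le\alpha_l-\beta_l\le\alpha_1-\beta_1<0.132$, and $\sum_i(i-1)Q_i=\sum_{p\le100}(p-1)^{-2}$. Therefore
\begin{align}\label{eq:beta}
\sum_{i\ge2}Q_i\,(1-\beta_1\cdots\beta_{i-1}) \ \le \ \delta+0.132\cdot1.376 \ < \ \delta+0.185.
\end{align}

We first bound $y_{k+1}x_{k-1}$ from below. Let $3\le j\le k+1$ and $y=y_j$. By \eqref{eq:ycrit} and log-concavity, $h_0<h_1<\cdots<h_j$. In particular $y\ge y_3>e^{10}$. From \eqref{eq:hrec} we get $j\le\lambda(y)+\tau(y)$, so $\lambda(y)>j-0.8$. The same recurrence gives $ih_i\ge\lambda(y)h_{i-1}$ for all $i\ge1$. Thus for $2\le i\le j$,
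\begin{align*}
\frac{h_{j-i}}{h_j} \ \le \ \frac{h_{j-i}}{h_{j-1}} \ \le \ \prod_{l=1}^{i-1}\frac{j-l}{j-0.8} \ \le \ \alpha_1\cdots\alpha_{i-1}.
\end{align*}
Inserting this in \eqref{eq:hrec} yields $j\le\lambda(y)+\tau(y)-\delta$. By \eqref{eq:RS} we have $e^{\lambda(y)-B}<\log y+1$. So with $Y=\exp(k+1+\delta-0.7732-B)$,
\begin{align}\label{eq:ylower}
\log y_j \ \ge \ e^{j-k-1}\,Y-1\qquad(3\le j\le k+1).
\end{align}
By \eqref{eq:lowergrowth} we have $x_{k-1}\ge y_{k-1}y_{k-2}\cdots y_{k-7}$, and hence
\begin{align}\label{eq:budget}
\log(y_{k+1}x_{k-1}) \ \ge \ (1+e^{-2}+e^{-3}+\cdots+e^{-8})\,Y-8 \ > \ 1.2139\,Y-8.
\end{align}

Next we bound $x_k$ from above. Let $N$ be the least positive integer such that
\begin{align*}
m:=\lambda(100)+\tau(100)+H_{N+1}-1 \ \ge \ k+\delta+0.185.
\end{align*}
Then $N>200$, and so $m<k+0.36$. We shall show that $c_k>c_{k-1}$.

Let $c_j^{(l)}$ be the coefficients of $C(z)/(1+z/l)$. Like the $c_j$, they are positive and log-concave for $j\ge0$. We have $c_j=c_j^{(l)}+c_{j-1}^{(l)}/l$, and by logarithmic differentiation
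\begin{align}\label{eq:crec}
jc_j=\sum_{l=1}^N\frac{c^{(l)}_{j-1}}{l}+\sum_{i\ge1}Q_i\,c_{j-i}.
\end{align}
We claim that
\begin{align}\label{eq:cratio}
jc_j \ \le \ (k+0.6)\,c_{j-1}\qquad(1\le j\le k).
\end{align}
Let $\rho=c_{j-2}/c_{j-1}$. If $\rho\ge1$, then $c_j\le c_{j-1}$ and \eqref{eq:cratio} is clear. Suppose $\rho<1$. By log-concavity, $c_{j-i}\le\rho^{i-1}c_{j-1}$ for $i\ge1$, and
\begin{align*}
\rho=\frac{c^{(l)}_{j-2}+c^{(l)}_{j-3}/l}{c^{(l)}_{j-1}+c^{(l)}_{j-2}/l} \ \le \ \frac{c^{(l)}_{j-2}}{c^{(l)}_{j-1}}.
\end{align*}
The latter bound gives $c_{j-1}\ge(1+\rho/l)c^{(l)}_{j-1}$. So by \eqref{eq:crec},
\begin{align*}
\frac{jc_j}{c_{j-1}} \ \le \ \sum_{l=1}^N\frac1{l+\rho}+\sum_{p\le100}\frac1{p-\rho}.
\end{align*}
The right side is convex in $\rho\in[0,1]$. It equals $m$ at $\rho=1$, and at $\rho=0$ it is less than $m+1-\tau(100)<k+0.6$. This proves \eqref{eq:cratio}.

Suppose now that $c_k\le c_{k-1}$. Then $c^{(l)}_k\le c^{(l)}_{k-1}$ for every $l$, since otherwise log-concavity would give $c^{(l)}_{k-2}<c^{(l)}_{k-1}<c^{(l)}_k$ and so $c_{k-1}<c_k$. It follows that $c^{(l)}_{k-1}/l\ge c_k/(l+1)$. Moreover, \eqref{eq:cratio} gives $c_{k-i}\ge\beta_1\cdots\beta_{i-1}\,c_k$ for all $i\ge1$. Using these bounds in \eqref{eq:crec} with $j=k$, and then \eqref{eq:beta}, we obtain
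\begin{align*}
k \ \ge \ m-\sum_{i\ge2}Q_i\,(1-\beta_1\cdots\beta_{i-1}) \ > \ m-\delta-0.185 \ \ge \ k,
\end{align*}
which is absurd. Hence $c_k>c_{k-1}$, and Lemma \ref{lma:model} applies.

By the minimality of $N$,
\begin{align*}
\log N+\gamma \ < \ H_N \ < \ k+1+\delta+0.185-\lambda(100)-0.77,
\end{align*}
so $u_{100}N<e^{0.1882}\,Y<1.2071\,Y$. Therefore
\begin{align}\label{eq:xupper}
\log x_k \ \le \ 1.2071\,Y+5k.
\end{align}
Since $Y>0.96\,e^k$ and $k\ge10$, we have $0.0068\,Y>5k+8$. Comparing \eqref{eq:xupper} with \eqref{eq:budget} completes the proof of Proposition \ref{prop:growth}. \qed

\medskip

From \eqref{eq:lowergrowth}, \eqref{eq:ylower}, and \eqref{eq:xupper} we also record that
\begin{align}\label{eq:size}
\log x_k\asymp\log y_k\asymp e^k\quad(k\ge1),\qquad\qquad x_k\le y_{k+1}^2\quad(k\ge10).
\end{align}

\section{Asymptotic behavior for large $x$}\label{sec:large}

\subsection{Reciprocal sums of almost primes}
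Write $L=\log\log x$. Selberg's formula \cite{Sel}, \cite[\S7.4]{MV} states that, uniformly for $|z|=1$ and $x\ge2$,
\begin{align*}
\sum_{n\le x}z^{\Omega(n)}=zG(z)\,x(\log x)^{z-1}+O\big(x(\log x)^{\operatorname{Re}z-2}\big),
\end{align*}
where $G(z)=\Gamma(1+z)^{-1}\prod_p(1-z/p)^{-1}(1-1/p)^z$. By partial summation, for large $x$,
\begin{align*}
\sum_{k\ge0}W_k(x)z^k=G(z)e^{Lz}+O(L).
\end{align*}
We have $G(z)=1+\eta(z-1)+O(|z-1|^2)$, where $\eta=B+\tau(\infty)-1=0.0346\cdots$. For fixed $a$, the mean of $|z-1|^a|e^{Lz}|$ on the unit circle is $O(e^LL^{-(a+1)/2})$. Put $\pi_k=L^k/k!$ and $\pi_{-1}=\pi_{-2}=0$. Cauchy's formula then gives, uniformly in $k\ge0$,
\begin{align}
W_k(x)&=(1-\eta)\pi_k+\eta\,\pi_{k-1}+O(e^LL^{-3/2}),\label{eq:W1}\\
W_k(x)-W_{k-1}(x)&=\pi_k-\pi_{k-1}+O(e^LL^{-3/2}),\label{eq:W2}\\
W_k(x)-W_{k-1}(x)&=\pi_k-\pi_{k-1}-\eta(\pi_k-2\pi_{k-1}+\pi_{k-2})+O(e^LL^{-2}).\label{eq:W3}
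\end{align}
By \eqref{eq:W1} and Stirling's formula,
\begin{align}\label{eq:maxW}
\max_kW_k(x)=\frac{\log x}{\sqrt{2\pi L}}\big(1+O(1/L)\big),
\end{align}
and any maximizing $k$ is $L+O(1)$. Since $\pi_{k-1}=\pi_kk/L$, for $k=L+O(1)$ the formula \eqref{eq:W3} becomes
\begin{align}\label{eq:diff}
W_k(x)-W_{k-1}(x)=\big(L+\eta-k+o(1)\big)\frac{\log x}{\sqrt{2\pi}\,L^{3/2}}.
\end{align}

Let $\ell(t)=\log\log\max(t,e^e)$. From \eqref{eq:W2} we obtain, for all $k\ge0$ and $1\le t'\le t$,
\begin{align}\label{eq:diffbound}
|W_k(t')-W_{k-1}(t')| \ \ll \ \big(1+|k-\ell(t)|\big)\,e^{\ell(t)}\ell(t)^{-3/2}.
\end{align}
Indeed, this is immediate for $t'=t$. Replacing $t$ by $t'$ multiplies the right side by at most $(1+v)^{5/2}e^{-v}\ll1$, where $v=\ell(t)-\ell(t')$.

\subsection{Proof of Theorem \ref{thm:asym}}
By \eqref{eq:maxW}, it suffices to prove the first assertion.

For the lower bound, let $k$ maximize $W_k(x)$. Fix a small $\epsilon\in(0,1/4)$, and let $\mathcal P$ be the set of primes in $(x^{1-2\epsilon},x^{1-\epsilon}]$. From $\N_k\cap[1,x]$ remove the multiples of primes in $\mathcal P$, and put in their place the members of $\N_{k-1}\cap[1,x]$ divisible by a prime in $\mathcal P$. The resulting set is primitive, and its reciprocal sum is
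\begin{align*}
W_k(x)+\sum_{p\in\mathcal P}\frac{W_{k-2}(x/p)-W_{k-1}(x/p)}p.
\end{align*}
Here $\log\log(x/p)$ lies between $L+\log\epsilon$ and $L+\log2\epsilon$, while $k=L+O(1)$. So if $\epsilon$ is small enough, \eqref{eq:diff} shows that each numerator is $\gg L^{-3/2}\log x$. As $\sum_{p\in\mathcal P}1/p\gg1$, the lower bound follows.

For the upper bound, let $K=\kappa(x)$, so that $K=L+O(1)$ by \eqref{eq:size}. For $n\le x$ put
\begin{align*}
\nu(n)=\min_{d\mid n}\big(\Omega(d)+\kappa(x/d)\big).
\end{align*}
Let $d_i$ be the product of the $i$ largest prime factors of $n$, counted with multiplicity. The minimum is attained at one of the $d_i$, since $\kappa$ is nondecreasing. By \eqref{eq:kappa}, the indicator function of $A_x$ is
\begin{align}\label{eq:indicator}
\mathbf 1_{\Omega(n)=\nu(n)}=\mathbf 1_{\Omega(n)=K}+\sum_{i=1}^{\Omega(n)}\big(\mathbf 1_{\Omega(n)=\nu(d_i)}-\mathbf 1_{\Omega(n)=\nu(d_{i-1})}\big).
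\end{align}
Call $d\in(1,x]$ a {\it record} if $\nu(d)<\nu(d/q)$, where $q$ is the least prime factor of $d$. Only those $d_i$ that are records contribute to the sum in \eqref{eq:indicator}. For a record $d$ we have $\nu(d)=\Omega(d)+\kappa(x/d)$. Put
\begin{align*}
t=x/d,\qquad j=\kappa(t),\qquad j'=\nu(d/q)-\Omega(d),
\end{align*}
so that $j<j'<K$. The integers $n\le x$ having $d$ among their $d_i$ are the products of $d$ with a $q$-smooth number up to $t$. Let $W_i(t;q)$ be the part of $W_i(t)$ coming from $q$-smooth numbers. Dividing \eqref{eq:indicator} by $n$ and summing, we get
\begin{align}\label{eq:records}
M(x)-W_K(x)=\sum_{d\text{ record}}\frac{W_j(t;q)-W_{j'}(t;q)}d.
\end{align}

Since $\nu(d/q)\le\Omega(d)-1+\kappa(tq)$, we have $\kappa(tq)\ge j'+1\ge j+2$. Thus $tq\ge x_{j+2}$ while $t<x_{j+1}$, and \eqref{eq:lowergrowth} gives
\begin{align}\label{eq:rough}
q>y_{j+2}.
\end{align}
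If $j\ge9$, then $t<q^2$ by \eqref{eq:size}, and so
\begin{align*}
W_i(t;q)=W_i(t)-\sum_{q<p\le t}\frac{W_{i-1}(t/p)}p,\qquad \sum_{q<p\le t}\frac1p\ll1.
\end{align*}
As $\ell(t)=j+O(1)$, applying \eqref{eq:diffbound} to the successive differences with $j<i\le j'$ yields
\begin{align*}
|W_j(t;q)-W_{j'}(t;q)| \ \ll \ (K-j)^2\,e^j\,(j+1)^{-3/2}.
\end{align*}
This also holds for $j<9$, when $t$ is bounded.

The records with a given value of $j$ lie in $(x/x_{j+1},x]$, and by \eqref{eq:rough} they have no prime factor up to $y_{j+2}$. By the standard upper bound sieve, for all $v\ge1$ and $y\ge2$ the number of integers in $(1,v]$ with no prime factor up to $y$ is $O(v/\log y)$. So by partial summation and \eqref{eq:size}, the reciprocal sum of these records is $\ll\log x_{j+1}/\log y_{j+2}\ll1$. Returning to \eqref{eq:records},
\begin{align*}
M(x)-W_K(x) \ \ll \ \sum_{0\le j<K}(K-j)^2\frac{e^j}{(j+1)^{3/2}} \ \ll \ \frac{e^K}{K^{3/2}} \ \ll \ \frac{\log x}{L^{3/2}}.
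\end{align*}
This completes the proof. \qed

\subsection{Open questions}
We have shown that $\log\log x_k-k$ is bounded. We expect that it converges, and it would be of interest to identify the limit. One may also ask for the extremal primitive set of squarefree integers up to $x$. Our argument does not apply as it stands, because the dilates in Lemma \ref{lma:adjoin} need not be squarefree. Finally, Lemmas \ref{lma:divide} and \ref{lma:adjoin} hold for any positive completely multiplicative weight, but we do not know whether the extremal sets for the weight $n^{-s}$, with $0<s<1$, have a description as simple as \eqref{eq:kappa}.

\begin{thebibliography}{99}

\bibitem{AKS} R. Ahlswede, L. Khachatrian, and A. S\'ark\"ozy, {\it On the density of primitive sets}, J. Number Theory {\bf 109} (2004), 319--361.

\bibitem{Alex} B. Alexeev, K. Barreto, Y. Li, J. D. Lichtman, L. Price, J. I. Shah, Q. Tang, and T. Tao, {\it Primitive sets and von Mangoldt chains: Erd\H os Problem \#1196 and beyond}, arXiv:2605.00301.

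\bibitem{And} I. Anderson, {\it On primitive sequences}, J. London Math. Soc. {\bf 42} (1967), 137--148.

\bibitem{BM} W. D. Banks and G. Martin, {\it Optimal primitive sets with restricted primes}, Integers {\bf 13} (2013), \#A69.

\bibitem{Beh} F. Behrend, {\it On sequences of numbers not divisible one by another}, J. London Math. Soc. {\bf 10} (1935), 42--44.

\bibitem{DeT} D. W. DeTemple, {\it A quicker convergence to Euler's constant}, Amer. Math. Monthly {\bf 100} (1993), 468--470.

\bibitem{DHL} D. Duffus, D. Howard, and I. Leader, {\it The width of downsets}, arXiv:1710.05714.

\bibitem{Erd} P. Erd\H os, {\it Note on sequences of integers no one of which is divisible by any other}, J. London Math. Soc. {\bf 10} (1935), 126--128.

\bibitem{Erd48} P. Erd\H os, {\it On the integers having exactly $k$ prime factors}, Ann. of Math. {\bf 49} (1948), 53--66.

\bibitem{ESS} P. Erd\H os, A. S\'ark\"ozy, and E. Szemer\'edi, {\it On an extremal problem concerning primitive sequences}, J. London Math. Soc. {\bf 42} (1967), 484--488.

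\bibitem{GLW} O. Gorodetsky, J. D. Lichtman, and M. D. Wong, {\it On Erd\H os sums of almost primes}, C. R. Math. Acad. Sci. Paris {\bf 362} (2024), 1571--1596.

\bibitem{Har} L. H. Harper, {\it The morphology of partially ordered sets}, J. Combin. Theory Ser. A {\bf 17} (1974), 44--58.

\bibitem{HK} W. N. Hsieh and D. J. Kleitman, {\it Normalized matching in direct products of partial orders}, Stud. Appl. Math. {\bf 52} (1973), 285--289.

\bibitem{Kuch} P. Kucheriaviy, {\it Erd\H os inequality for primitive sets}, arXiv:2406.05896.

\bibitem{L20} J. D. Lichtman, {\it Almost primes and the Banks--Martin conjecture}, J. Number Theory {\bf 211} (2020), 513--529.

\bibitem{L23} J. D. Lichtman, {\it A proof of the Erd\H os primitive set conjecture}, Forum Math. Pi {\bf 11} (2023), e18.

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, {\it Multiplicative Number Theory I: Classical Theory}, Cambridge University Press, 2007.

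\bibitem{Pad} J. S. Padhi, {\it Monotonicity of Erd\H os sums}, arXiv:2611.11418.

\bibitem{Pil} S. S. Pillai, {\it On numbers which are not multiples of any other in the set}, Proc. Indian Acad. Sci. Sect. A {\bf 10} (1939), 392--394.

\bibitem{RS} J. B. Rosser and L. Schoenfeld, {\it Approximate formulas for some functions of prime numbers}, Illinois J. Math. {\bf 6} (1962), 64--94.

\bibitem{Sel} A. Selberg, {\it Note on a paper by L. G. Sathe}, J. Indian Math. Soc. {\bf 18} (1954), 83--87.

\bibitem{Sp} E. Sperner, {\it Ein Satz \"uber Untermengen einer endlichen Menge}, Math. Z. {\bf 27} (1928), 544--548.

\end{thebibliography}

\end{document}
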